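\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage[centering,text={14.5cm,22cm}]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\LH}{\mathrm{LH}}
\newcommand{\spe}{\operatorname{sp}}
\newcommand{\Pic}{\operatorname{Pic}}
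\newcommand{\ev}{\operatorname{ev}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\virt}{\mathrm{virt}}

\begin{document}

\title{The Tropical Vertex Without Toric Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study log Calabi--Yau pairs with maximal boundary which need not have a toric model. We reconstruct their logarithmic Gromov--Witten invariants from the two-dimensional strata and the Picard groups of the three-dimensional strata. The hypothesis is a Lefschetz-type condition, which holds whenever the two-dimensional strata have generic periods. For threefolds the result covers curves of every genus having contact with the boundary. In arbitrary dimension it covers the counts of $\AA^1$-curves and the invariants of the Frobenius structure conjecture. We deduce a corresponding statement for maximally degenerating Calabi--Yau threefolds. As an example we treat the cubic threefold, which is irrational.
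\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
A \emph{maximal pair} $(X,D)$ consists of a smooth connected complex projective variety $X$ of dimension $n$ and a simple normal crossing anticanonical divisor $D=\sum D_i$ with a zero-dimensional stratum. We assume that all intersections of the $D_i$ are connected, as can be arranged by blowing up strata. Counts of curves in $X$ with prescribed tangency along $D$ are the input of the mirror constructions in \cite{GHK,GSwall}, and one would like to compute them from classical data.

For surfaces this was done by Gross, Pandharipande and Siebert \cite{GPS}. Arg\"uz and Gross \cite{AG} did it in all dimensions, in genus zero, when $X$ is the blow-up of a toric variety along disjoint general hypersurfaces in its boundary divisors. Both proofs start from such a \emph{toric model} and degenerate $X$ so as to undo the blow-up. Every maximal pair of dimension two has a toric model after blowing up strata. This fails from dimension three on, where $X$ need not even be rational. Arg\"uz and Gross also ask whether their results have a version in higher genus.

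What a maximal pair always has is its boundary. Its two-dimensional strata are Looijenga pairs, whose deformation types are given by lattice data \cite{GHK2,Fr}. We show that under a mild condition these surfaces, with some linear algebra, can take the place of a toric model.

\subsection{Main results}
Let $n\ge 3$. We call $(X,D)$ \emph{tight} if the following holds for each three-dimensional stratum $T$: a class in $H^2(T,\QQ)$ which vanishes on all components of $\partial T$ but one vanishes on that one too. The blow-ups in \cite{AG} are tight, and so is every pair whose two-dimensional strata have very general periods (Lemma~\ref{lem:criteria}).

The \emph{Picard data} of $(X,D)$ consist of the dual complex of $D$, the deformation type of each two-dimensional stratum $S$ with its normal bundles, and the images of the restriction maps
\[
H^2(T,\QQ)\longrightarrow\bigoplus_{S\subset\partial T}H^2(S,\QQ),\qquad \dim T=3 .
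\]
To label the invariants we also record the classes and degrees in $X$ of curves on the surfaces $S$. Definition~\ref{def:matching} says precisely when two pairs have the same Picard data.

\begin{theorem}\label{thm:A}
Let $(X,D)$ be a tight maximal pair of dimension three. In every genus, the logarithmic Gromov--Witten classes of $(X,D)$ with one or more markings, all of non-zero contact order, are determined by the Picard data.
\end{theorem}

\begin{theorem}\label{thm:B}
Let $(X,D)$ be a tight maximal pair of any dimension. The Picard data determine
\begin{enumerate}
\item the virtual number of $\AA^1$-curves of given class and contact order whose boundary point lies on a given curve in a two-dimensional stratum, on $X$ or on any blow-up of $X$ along strata;
\item the genus zero invariants $N_\beta(u_1,\dots,u_k)$ of the Frobenius structure conjecture.
\end{enumerate}
\end{theorem}

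\begin{theorem}\label{thm:C}
Let $\cX\to\Delta$ be a projective maximal Kulikov degeneration of Calabi--Yau threefolds whose components $X_v$ are tight. For every genus $g$ and every class $\beta$ of positive degree, the number
\[
N_{g,\beta}(\cX_t)-\sum_v N_{g,\beta}(X_v,\partial X_v)
\]
is determined by the Picard data of the components.
\end{theorem}

The subtracted terms count curves in one component with no contact with its boundary. They vanish, for instance, if $\partial X_v$ supports an ample divisor. The precise statements are Theorem~\ref{thm:threefold}, Corollary~\ref{cor:genus0} and Theorem~\ref{thm:CY}. Their proofs give a recursion (\S\ref{sec:recursion}) whose initial values are invariants of toric varieties and of toric bundles over the surfaces $S$. No curve count on a stratum of dimension three or more is put in.

The idea is easiest to see for $\AA^1$-curves of a fixed class on a threefold. Their boundary points trace out a divisor class $Z$ on a surface $S\subset D$. When the boundary point reaches $\partial S$ the curve breaks, so $Z|_{\partial S}$ is known from invariants of lower order. This leaves $Z$ undetermined by an element of $(\partial S)^\perp\subset H^2(S)$, which tropical curves do not detect. To find it we consider the divisor $W\subset X$ swept out by the curves. Its restrictions to the other components of $D$ are again known from invariants of lower order. Its restriction to $S$ is a positive multiple of $Z$, up to known terms. Tightness then determines $Z$.

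The results have three limitations. We do not know whether tightness can be removed. We do not determine the subtracted terms in Theorem~\ref{thm:C}. Finally, we do not treat negative contact orders, so we do not recover every wall of the canonical scattering diagram as \cite{AG} does for toric models. Theorem~\ref{thm:B} gives the traces of products of theta functions \cite{Joh}, and these determine the mirror algebra whenever the trace pairing is non-degenerate.

\subsection{Related work}
Bousseau \cite{Bou} extended \cite{GPS} to higher genus, and Parker \cite{Par2} gave a tropical formula in all genera for toric threefolds. Keel and Yu \cite{KY} proved the Frobenius structure conjecture for affine varieties containing a torus. Goncharov \cite{Gon} studies the canonical scattering diagram of a resolved toric degeneration. In each case a toric structure is part of the input.

The closest general result is that of Maulik and Ranganathan \cite{MR2}, who reconstruct the logarithmic theory of any simple normal crossing pair from the absolute theories of its strata. These include the absolute theory of $X$ itself. Our induction, in which insertions are moved into the boundary until the curves break, follows \cite{MP,MR2,MR3}. It rests on the degeneration formula of \cite{R,MR1}, which we use in the local form that Parker \cite{Par1} gave for exploded manifolds. Parker \cite{Par3} has also shown that the invariants of a log Calabi--Yau threefold are Lagrangian correspondences. That is a different constraint on the boundary values of a family of curves. Restricting a ruled surface to a hyperplane is a classical way to count lines (see \S\ref{sec:example}). The new point here is that this kind of relation closes the induction.

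\section{Logarithmic Gromov--Witten classes and tropical curves}\label{sec:review}

\subsection{Pairs and their logarithmic cohomology}
By a \emph{pair} we mean a smooth connected projective variety $V$ with a simple normal crossing divisor $\partial V$ whose components have connected intersections. We write $\Sigma(V)$ for its cone complex and consider only rational points of it. A \emph{model} of $V$ is a pair obtained by subdividing $\Sigma(V)$. All cohomology has rational coefficients, and
\[
\LH^*(V):=\varinjlim H^*(\widetilde V),
\]
the limit being over all models. This ring has pull-backs along logarithmic morphisms. It has push-forwards along projections $V\times V_1\to V$, which satisfy the projection formula and base change. Push-forwards are computed on models on which the map sends cones onto cones. We refer to \cite{MR1} for this formalism. A rational piecewise linear function $\varphi$ on $\Sigma(V)$ defines a boundary divisor on some model, with class $[\varphi]\in\LH^2(V)$.

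A point $x\in\Sigma(V)$ defines a pair $V_x$, up to the choice of a model. It is the component of the special fibre corresponding to the ray through $(x,1)$, in a modification of $V\times\AA^1$ after base change. Pulling back to this family and restricting to $V_x$ gives the \emph{specialization}
\[
\spe_x:\LH^*(V)\longrightarrow\LH^*(V_x).
\]
The map $\spe_0$ is the identity, and $\spe_y\spe_x\alpha=\spe_{x+\epsilon y}\alpha$ for small $\epsilon>0$. Suppose that $\alpha\in H^*(\widetilde V)$ and that $x$ is in the relative interior of a cone $\kappa$ of $\Sigma(\widetilde V)$, with stratum $\widetilde V_\kappa$. Then $\spe_x\alpha$ is the pull-back of $\alpha|_{\widetilde V_\kappa}$ along a surjection $V_x\to\widetilde V_\kappa$. In particular
\begin{equation}\label{eq:sp}
\spe_x\alpha=0\quad\Longleftrightarrow\quad\alpha|_{\widetilde V_\kappa}=0 .
\end{equation}

\subsection{Local models of a maximal pair}
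Let $(X,D)$ be a maximal pair, and write $D_\sigma$ for the stratum of a cone $\sigma$ of $\Sigma(X)$. Each stratum is again a maximal pair \cite[Thm.~4.40]{Kol} and is rationally connected \cite[Prop.~19]{KX}. Strata of dimension at most one are toric. We set
\[
X_\sigma:=\prod_{D_i\supset D_\sigma}\PP\big(\cO\oplus\cO(D_i)|_{D_\sigma}\big),
\]
the product being taken over $D_\sigma$. Its boundary consists of the zero and infinity divisors of the factors and the preimage of $\partial D_\sigma$. This is a maximal pair of dimension $n$, with $X_{\{0\}}=X$ and
\[
\Sigma(X_\sigma)=\Sigma(D_\sigma)\times\RR^{\dim\sigma}.
\]
A \emph{cell} of $\Sigma(X_\sigma)$ is the product of a cone of $\Sigma(D_\sigma)$ with $\RR^{\dim\sigma}$.

More generally, an \emph{$X$-bundle} is a model $V$ of a toric bundle over a stratum $D_\tau$, built from tensor products of the line bundles $\cO(\pm D_i)$. Its \emph{level} is $\dim D_\tau$. The strata of $V$ and the pairs $V_x$ are again $X$-bundles. The \emph{level} of $x\in\Sigma(V)$ is the level of $V_x$. It equals the codimension of the smallest cone of $\Sigma(D_\tau)$ containing the image of $x$. For $V=X_\sigma$, the pair $V_x$ is a model of $X_\rho$ for some $\rho\supseteq\sigma$.

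\begin{lemma}\label{lem:descent}
Let $\pi:V\to D_\tau$ be an $X$-bundle and $\alpha\in H^2(V)$. Then $\alpha=\pi^*a+[\varphi]$ for some $a\in H^2(D_\tau)$ and some $\varphi$. If $\alpha$ has degree zero on every one-dimensional stratum of $V$, then $\alpha\in\pi^*H^2(D_\tau)$.
\end{lemma}

\begin{proof}
As $V$ is rationally connected, $H^2(V)=\Pic(V)_\QQ$. The interior of $V$ is a torus bundle over the interior of $D_\tau$, so $\Pic(D_\tau)$ surjects onto its Picard group. This gives the first claim.

Write $\Sigma(V)=\Sigma(D_\tau)\times\RR^r$ and let $\rho$ be a maximal cone of $\Sigma(D_\tau)$. The kinks of $\varphi$ in the interior of $\rho\times\RR^r$ are the degrees of $\alpha$ on one-dimensional strata contracted by $\pi$. They vanish, so $\varphi$ is linear on each $\rho\times\RR^r$. In particular its restriction to $\RR^r$ is a linear function $\chi$. The class of $(b,y)\mapsto\chi(y)$ is pulled back from $D_\tau$, since a character of the fibre torus is a rational section of a line bundle from the base. The function $\varphi-\chi$ is pulled back from $\Sigma(D_\tau)$ and is linear on its cones. So its class is also pulled back from $D_\tau$.
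\end{proof}

\subsection{Gromov--Witten classes}
Fix an abelian group $\sA$ and homomorphisms
\[
H_2(X,\ZZ)\longrightarrow\sA\xrightarrow{\ \deg\ }\ZZ
\]
whose composition is given by an ample class. The \emph{class} of a curve in $X_\sigma$ means its image in $\sA$.

A contact order is an integral point $u\in\Sigma(X_\sigma)$. Its \emph{evaluation space} $E_u$ is $X_\sigma$ if $u=0$. Otherwise it is the divisor of the ray through $u$ on a suitable model, with its own boundary. It is an $X$-bundle. A ray $y+\RR_{\ge0}u$ lying in a cell defines, modulo $\RR u$, a point of $\Sigma(E_u)$, which we call its \emph{position}. A ray starting at the origin has position $0$.

Let $g\ge0$, $\beta\in\sA$ and $\bu=(u_1,\dots,u_k)$. The space of connected stable logarithmic maps to $X_\sigma$ with these data \cite{AC,GSlog} is proper, of virtual dimension
\begin{equation}\label{eq:vdim}
(n-3)(1-g)+k .
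\end{equation}
Its virtual class is compatible with logarithmic modifications \cite{AW}. Evaluation gives the \emph{Gromov--Witten class}
\[
\Gamma=\Gamma_{g,\beta}(X_\sigma;\bu)\in\LH^*(E_{u_1}\times\dots\times E_{u_k}).
\]
Its pairing with $\alpha$ is the integral of $\ev^*\alpha$ over the virtual class, including for the exotic insertions $\alpha$ of \cite{MR1}.

We often divide the markings into \emph{outputs} and \emph{inputs}, and choose $\alpha_a\in\LH^*(E_{u_a})$ for each input $a$. Then $\Gamma(\alpha)$ denotes the push-forward of $\Gamma\cup\prod\alpha_a$ to the product of the evaluation spaces of the outputs.

The \emph{order} of $(g,\beta,\bu)$ is
\[
(\deg\beta,\ 2g-2+k)\in\ZZ_{\ge0}\times\ZZ_{\ge-2}.
\]
Orders are compared lexicographically, which is a well-ordering. We only consider data of positive order, that is, of order at least $(0,1)$.

\subsection{The gluing formula}
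We use two kinds of degeneration $\cY$. The first is the trivial family $X_\sigma\times\AA^1$, for which we put $P=\Sigma(X_\sigma)$. The second is a projective maximal Kulikov degeneration as in \S\ref{sec:CY}, for which $P$ is the dual complex. In either case a point $y\in P$ gives a pair $Y_y$, the corresponding component of a modification of $\cY$.

\begin{definition}
A \emph{tropical curve} $\gamma$ in $P$ is a finite connected graph with labelled legs, with a genus $g_v$ and a class $\beta_v$ at each vertex, and a map to $P$. Each edge and each leg maps linearly, with integral slope, into one cell. If $\bu_v$ denotes the outgoing slopes at $v$, we require $(g_v,\beta_v,\bu_v)$ to have positive order.
\end{definition}

The genus of $\gamma$ is $b_1(\gamma)+\sum g_v$, its class is $\sum\beta_v$, and its contact orders are the slopes of its legs. Thus
\begin{equation}\label{eq:additive}
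\text{the order of $\gamma$ is the sum of the orders of its vertices.}
\end{equation}
A vertex $v$ at the point $y$ has a class $\Gamma_v=\Gamma_{g_v,\beta_v}(Y_y;\bu_v)$. We need not impose balancing, because $\Gamma_v=0$ when it fails. The two ends of an edge $e$ of non-zero slope have the same evaluation space $E_e$. If no edge is contracted, we define
\begin{equation}\label{eq:glue}
\Gamma_\gamma:=\pr_*\,\mathrm{diag}^*\Big(\prod_v\Gamma_v\Big).
\end{equation}
Here $\mathrm{diag}$ is the product of the diagonals $E_e\to E_e\times E_e$, and $\pr$ projects to the evaluation spaces of the legs.

\begin{theorem}[{\cite[Thm.~B]{R}, \cite[Thm.~B]{MR1}}]\label{thm:gluing}
Fix $(g,\beta,\bu)$, and let $\sM$ be the polyhedral space of tropical curves with these data, for a finite set of types containing all those that occur. A subdivision of $\sM$ gives, after base change, a modification of the relative space of logarithmic maps to $\cY$. Its special fibre is a sum, with multiplicities, of virtual divisors indexed by the vertices $\gamma$ of the subdivision. If no edge of $\gamma$ is contracted, evaluation pushes the term of $\gamma$ forward to $c_\gamma\Gamma_\gamma$. The number $c_\gamma\in\QQ_{>0}$ depends only on the tropical curve. It equals $1$ if $\gamma$ is a single vertex at a vertex of $P$.
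\end{theorem}

The decomposition is due to \cite{ACGS}. The references state the gluing for rigid curves whose vertices and edges lie on vertices and edges of $P$. Any $\gamma$ without contracted edges becomes such a curve after subdividing $P$, and the bivalent vertices created by the subdivision contribute the identity. The pull-back $\mathrm{diag}^*$ in $\LH^*$ is written there as intersection with the strict transform of the diagonal. We shall not need the value of $c_\gamma$.

The following consequence has the form of Parker's formula \cite{Par1}.

\begin{proposition}\label{prop:local}
Let $\Gamma$ be a Gromov--Witten class of $X_\sigma$ with input classes $\alpha_a$, and let $E$ be the product of the evaluation spaces of the outputs. For $x\in\Sigma(E)$,
\begin{equation}\label{eq:local}
\spe_x\Gamma(\alpha)=\sum_\gamma c_\gamma\,\Gamma_\gamma(\spe\alpha).
\end{equation}
The sum is over all tropical curves with the given data and no contracted edge whose output legs have position $x$. Each $\alpha_a$ is specialized at the position of its leg. Only finitely many terms are non-zero.
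\end{proposition}

\begin{proof}
Apply Theorem~\ref{thm:gluing} to the trivial family. Choose subdivisions of $\sM$ and $\Sigma(E)$ so that $x$ is a vertex, the classes $\ev^*\alpha_a$ and $\Gamma(\alpha)$ are defined, and $\sM\to\Sigma(E)$ sends cells onto cells \cite{AK}. These conditions involve only positions of legs. They do not involve the length of a contracted edge, so we may assume that no vertex of $\sM$ has such an edge.

Let $\mathcal E$ be the resulting modification of $E\times\AA^1$, after a base change making its special fibre reduced. Cap the virtual class of the whole family with the $\ev^*\alpha_a$ and push it forward to $\mathcal E$. Since the family is trivial, the result is the pull-back of $\Gamma(\alpha)$. Its intersection with the component $E_x$ is therefore $\spe_x\Gamma(\alpha)$.

We can instead intersect with $E_x$ before pushing forward. Vertices of $\sM$ map to vertices of $\Sigma(E)$. So the pull-back of $E_x$ consists of the virtual divisors of the vertices over $x$, with the multiplicities they have in the special fibre. Theorem~\ref{thm:gluing} now gives \eqref{eq:local}, summed over these vertices. Any other curve over $x$ can be made a vertex by a star subdivision. This changes no other term of the identity, so its own term is zero.
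\end{proof}

Suppose that $\gamma$ is a tree with one output, and orient its edges towards that output. By the projection formula, $\Gamma_\gamma(\spe\alpha)$ is then computed one vertex at a time: the output class of each vertex is an input class of the next.

\section{Picard data}\label{sec:picard}

\subsection{Tight pairs}
\begin{definition}
A three-dimensional maximal pair $T$ is \emph{tight} if, for every component $S$ of $\partial T$, a class in $H^2(T)$ which restricts to zero on all other components of $\partial T$ restricts to zero on $S$. A maximal pair is tight if its three-dimensional strata are.
\end{definition}

The condition is invariant under deformation. It fails if $T$ is a blow-up along a curve in $S$ disjoint from $\partial S$.

\begin{lemma}\label{lem:criteria}
A three-dimensional maximal pair $T$ is tight in each of the following cases.
\begin{enumerate}
\item The one-dimensional strata span $H_2(T,\QQ)$.
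\item $\Pic(S)\to\Pic(\partial S)$ is injective for every component $S$ of $\partial T$.
\item $T$ is the blow-up of a smooth toric threefold along disjoint smooth curves, each lying in a toric divisor and transverse to its toric boundary.
\item $T$ is a model of a tight pair.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w\in H^2(T)$ vanish on all components of $\partial T$ except possibly $S$. Every one-dimensional stratum lies on two components, so $w$ has degree zero on it. This proves (1).

For (2), represent a multiple of $w$ by a line bundle $L$. It is trivial on each component other than $S$. The dual complex of $\partial T$ is a two-sphere \cite{KX}, and the vertices other than $S$ span a contractible subcomplex. Hence the trivializations can be glued, and $L$ is trivial on the union of these components. This union contains $\partial S$, so $L|_S$ is trivial.

In case (3), a connected centre $C$ meets at least two boundary curves of the toric surface containing it. Indeed, its intersection numbers with these curves are non-negative, are not all zero, and give a linear relation among the rays of the fan. So some exceptional fibre over $C$ lies in a component other than $S$, and $w$ has degree zero on it. Thus $w$ is pulled back from the toric threefold. It has degree zero on all invariant curves there, so it vanishes.

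In case (4), Lemma~\ref{lem:descent} shows that $w$ is pulled back from the tight pair. There it vanishes on all boundary components but at most one, hence on all of them. So $w$ vanishes on every component of $\partial T$.
\end{proof}

The condition in (2) holds for a very general Looijenga pair \cite{GHK2}. The three-dimensional strata of the blow-ups in \cite{AG} are as in (3).

\subsection{Matchings}
We compare two maximal pairs $(X,D)$ and $(X',D')$, and mark objects belonging to the second with a prime.

\begin{definition}\label{def:matching}
A \emph{matching} consists of the following.
\begin{enumerate}
\item An isomorphism of the dual complexes of $D$ and $D'$.
\item For each two-dimensional stratum $S$, a deformation of $(S,\partial S)$ to $(S',\partial S')$, preserving the labels of the boundary curves and taking each $\cO(D_i)|_S$ to $\cO(D'_i)|_{S'}$. We use it to identify the (co)homology of $S$ and $S'$.
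\item A group $\sA$ with a degree, as in \S\ref{sec:review}, which serves for both pairs.
\end{enumerate}
We require that the maps from $H_2(S,\ZZ)=H_2(S',\ZZ)$ to $\sA$ agree. We also require that $H^2(T)$ and $H^2(T')$ have the same image in $\bigoplus_{S\subset\partial T}H^2(S)$ for each three-dimensional stratum $T$.
\end{definition}

Fix a matching. Each $X$-bundle $V$ corresponds to an $X'$-bundle $V'$ with the same cone complex. Here we may work with iterated blow-ups of strata, which are cofinal among models.

\begin{lemma}\label{lem:transport}
For $X$-bundles $V_1,\dots,V_r$ of level at most two there are isomorphisms
\[
\LH^*(V_1\times\dots\times V_r)=\LH^*(V'_1\times\dots\times V'_r).
\]
They commute with products, with specialization, with pull-back along bundle projections and diagonals, and with push-forward along projections. They identify the Gromov--Witten classes of $X_\sigma$ and $X'_\sigma$ whenever $\dim D_\sigma\le2$.
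\end{lemma}

\begin{proof}
A bundle of level at most one is toric. Its fan depends only on the degrees of the $D_i$ on one-dimensional strata, which the matching preserves. A bundle over a surface $S$ deforms along with $S$ and its line bundles. Deform all the surfaces simultaneously and use parallel transport on each model of the product. The maps in the statement exist in these families. A family of toric pairs is locally trivial, so on toric factors the transport agrees with the identification given by the fan. The last claim is deformation invariance of logarithmic Gromov--Witten classes.
\end{proof}

For an $X$-bundle $V$ of any level, with $\alpha\in\LH^*(V)$ and $\alpha'\in\LH^*(V')$, write
\[
\alpha\sim\alpha'\quad\text{if}\quad\spe_x\alpha=\spe_x\alpha'\ \text{ for all $x$ of level at most two.}
\]
This relation is preserved by specialization. It means equality if $V$ has level at most two, or if the classes have degree zero.

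\begin{lemma}\label{lem:test}
If $\alpha\in H^2(V)$ and $\alpha'\in H^2(V')$ have the same restriction to every stratum of dimension at most two, then $\alpha\sim\alpha'$.
\end{lemma}

\begin{proof}
Let $x$ have level at most two, and let $V_\kappa$ be the corresponding stratum. The difference of the two restrictions to $V_\kappa$ is pulled back from the base of $V_\kappa$, by Lemma~\ref{lem:descent}. Some stratum of $V_\kappa$ maps birationally to this base. That stratum has dimension at most two, so the difference is zero.
\end{proof}

The next lemma is the only place where tightness is used in the proofs of the main theorems.

\begin{lemma}\label{lem:tight}
Let $T=D_\sigma$ be a tight stratum of dimension three, and let $S$ be a component of $\partial T$. Let $W\in\LH^2(X_\sigma)$ and $W'\in\LH^2(X'_\sigma)$. Suppose that $\spe_xW=\spe_xW'$ for every $x$ whose image in $\Sigma(T)$ does not lie on the closed ray of $S$. Then $W\sim W'$.
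\end{lemma}

\begin{proof}
Write $W'=\pi^*a'+[\varphi]$ as in Lemma~\ref{lem:descent}. By the definition of a matching, there is $a\in H^2(T)$ with the same restrictions to the boundary surfaces as $a'$. Put $W''=\pi^*a+[\varphi]\in\LH^2(X_\sigma)$. Then $W''\sim W'$.

The class $W-W''$ has zero specialization at all points of level at most one. By \eqref{eq:sp} it has degree zero on all one-dimensional strata of a model. Hence $W-W''=\pi^*w$ for some $w\in H^2(T)$, by Lemma~\ref{lem:descent}. Specializing over the other rays shows that $w$ vanishes on the components of $\partial T$ other than $S$. By tightness it vanishes on $S$. Therefore $W\sim W'$.
\end{proof}

\section{The divisor swept out by the curves}\label{sec:sweep}

In this section $D_\sigma$ has dimension three, and either $n=3$ or $g=0$. Fix data $(g,\beta,\bu)$ on $X_\sigma$ of order $o$, with $k\ge1$ and all $u_a\neq0$. Fix classes
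\[
\alpha_1=1\in\LH^0(E_{u_1}),\qquad\alpha_a\in\LH^2(E_{u_a})\quad(2\le a\le k).
\]
Let $Z_a\in\LH^*(E_{u_a})$ be obtained from $\Gamma_{g,\beta}(X_\sigma;\bu)$ by taking $a$ as the output and the $\alpha_b$, $b\ne a$, as inputs. By \eqref{eq:vdim}, $Z_1$ is a divisor class and $Z_a$ is a number for $a\ge2$. If $y\in\Sigma(X_\sigma)$ has level three, then $(X_\sigma)_y=X_\sigma$. We define $Z_a^y$ in the same way, with each $\alpha_b$ specialized at the position of $y+\RR_{\ge0}u_b$. Thus $Z_a^0=Z_a$.

Now add a marking of contact order zero. Take it as the output, with inputs $\alpha_1,\dots,\alpha_k$. By \eqref{eq:vdim} this gives a class
\[
W\in\LH^2(X_\sigma).
\]
It is the virtual class of the divisor swept out by the curves whose first boundary points trace out $Z_1$.

\begin{proposition}\label{prop:sweep}
For $x\in\Sigma(X_\sigma)$ of level at most two,
\begin{equation}\label{eq:sweep}
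\spe_xW=R_x+\sum_{(a,y)}c_{a,y}\;q_a^*\big(Z_a^y\cup\spe\alpha_a\big).
\end{equation}
The sum is over the pairs $(a,y)$ with $y$ of level three and $x\in y+\RR_{>0}u_a$. The numbers $c_{a,y}>0$ depend only on tropical data, and $q_a$ is the quotient of $(X_\sigma)_x$ by the one-parameter subgroup $u_a$. The class $R_x$ is the sum of those terms of \eqref{eq:local} in which every vertex of level three has order less than $o$.
\end{proposition}

\begin{proof}
A curve $\gamma$ in \eqref{eq:local} has order $o+(0,1)$. The vertex $v_0$ carrying the new marking lies at $x$, so it does not have level three. Suppose that $\gamma$ has a vertex $v$ at a point $y$ of level three, of order at least $o$. By \eqref{eq:additive}, the only vertices are $v$ and $v_0$, and their orders are $o$ and $(0,1)$.

The vertex $v_0$ carries the new marking and at least one edge. So it has genus zero and three flags. If $\Gamma_{v_0}\ne0$, then $\beta_{v_0}=0$ because the degree is ample. The curves at $v_0$ then lie in toric fibres, so the two other flags have opposite slopes. They cannot both be edges, since both would point from $x$ to $y$. So one of them is the leg of a marking $a$. Hence $x\in y+\RR_{>0}u_a$, and $v$ has the data $(g,\beta,\bu)$. Conversely, each pair $(a,y)$ in the statement gives exactly one such $\gamma$.

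A general map at $v_0$ parametrizes the orbit of $u_a$ through the image of the interior marking. These maps are unobstructed, since the logarithmic tangent bundle is trivial on the fibres. Therefore $\Gamma_{v_0}$ is the class of the graph of $(q_a,q_a)$. Substituting this in \eqref{eq:glue} gives the term in \eqref{eq:sweep}, with $c_{a,y}=c_\gamma$.
\end{proof}

\section{The main theorems}\label{sec:main}

\subsection{Threefolds in all genera}
If $n=3$ and $u\ne0$, then $E_u$ has level at most two. So the two sides of the following equality lie in the same ring, by Lemma~\ref{lem:transport}.

\begin{theorem}\label{thm:threefold}
Let $(X,D)$ and $(X',D')$ be matched tight maximal pairs of dimension three. For all $g$ and $\beta$, and all $\bu=(u_1,\dots,u_k)$ with $k\ge1$ and $u_a\ne0$,
\[
\Gamma_{g,\beta}(X;\bu)=\Gamma_{g,\beta}(X';\bu).
\]
\end{theorem}

\begin{proof}
We use induction on the order $o$. Put $E=\prod E_{u_a}$, and let $\delta\in\LH^{2k}(E)$ be the difference of the two sides.

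\smallskip
{\bf Step I. The difference vanishes on the boundary.}
Let $x\in\Sigma(E)$ be non-zero and let $\gamma$ be a curve in \eqref{eq:local}, with all markings as outputs. If $\gamma$ has one vertex, that vertex is not at the origin, since $x\ne0$. If $\gamma$ has several vertices, each has order less than $o$ and at least one flag. In both cases $\Gamma_v=\Gamma'_v$ for all $v$. This holds by induction for a vertex at the origin and by Lemma~\ref{lem:transport} for any other vertex. All evaluation spaces in \eqref{eq:glue} have level at most two, so $\Gamma_\gamma=\Gamma'_\gamma$. Thus $\spe_x\delta=0$. By \eqref{eq:sp}, $\delta$ vanishes on each boundary divisor of a model $p:\widetilde E\to E$ on which it is defined.

\smallskip
{\bf Step II. The difference is a tensor of divisor classes.}
A class in $\ker p_*$ restricts to zero on the interior of $\widetilde E$. It is therefore a sum of push-forwards from boundary divisors \cite[Cor.~8.2.8]{Del}, and so is orthogonal to $\delta$. Hence $\delta\in(\ker p_*)^\perp=p^*H^*(E)$. We regard $\delta$ as a class on $E$ which vanishes on every boundary divisor.

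Let $\Lambda_a\subset H^2(E_{u_a})$ be the subspace orthogonal to the boundary curves. The classes on the rational surface $E_{u_a}$ which vanish on all boundary curves form the space $\Lambda_a\oplus H^4(E_{u_a})$. By the K\"unneth formula, $\delta$ lies in the tensor product of these spaces. It has degree $2k$, so
\begin{equation}\label{eq:tensor}
\delta\in\Lambda_1\otimes\dots\otimes\Lambda_k .
\end{equation}

\smallskip
{\bf Step III. The swept divisor.}
If $E_{u_1}$ is toric, then $\Lambda_1=0$ and we are done. Otherwise $u_1$ lies on the ray of a component $S$ of $D$. Choose any $\alpha_a\in H^2(E_{u_a})$ for $a\ge2$, and apply Proposition~\ref{prop:sweep} to both pairs. The only point of level three is $y=0$.

We have $R_x=R'_x$ by induction and Lemma~\ref{lem:transport}, as in Step I. For $a\ge2$, the number $Z_a-Z'_a$ is computed by integrating the first factor of \eqref{eq:tensor} over the surface $E_{u_1}$. That factor has degree two, so $Z_a=Z'_a$. The term $a=1$ occurs in \eqref{eq:sweep} only for $x$ on the ray of $S$. Hence Lemma~\ref{lem:tight} applies and gives $W\sim W'$. Taking $x=u_1$ in \eqref{eq:sweep} yields
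\[
c_{1,0}\,q_1^*(Z_1-Z'_1)=0 .
\]
As $q_1^*$ is injective, $Z_1=Z'_1$. The $\alpha_a$ were arbitrary, so $\delta=0$ by \eqref{eq:tensor} and Poincar\'e duality.
\end{proof}

\subsection{Genus zero in all dimensions}
For the induction we must treat all the local models $X_\sigma$ together.

\begin{theorem}\label{thm:genus0}
Let $(X,D)$ and $(X',D')$ be matched tight maximal pairs of dimension $n\ge3$. Fix $\sigma$ and genus zero data $(0,\beta,\bu)$ on $X_\sigma$ with $k\ge1$ and all $u_a\ne0$. For $2\le a\le k$, let $\alpha_a\sim\alpha'_a$ be classes of degree $0$ or $2$ on $E_{u_a}$ and $E'_{u_a}$. Then the outputs
\[
Z=\Gamma_{0,\beta}(X_\sigma;\bu)(\alpha),\qquad Z'=\Gamma_{0,\beta}(X'_\sigma;\bu)(\alpha')
\]
at the first marking satisfy $Z\sim Z'$.
\end{theorem}

\begin{proof}
If $f$ of the inputs have degree zero, then $Z$ has degree $2-2f$ by \eqref{eq:vdim}. So it is a divisor class, a number, or zero. For $\dim D_\sigma\le2$ the theorem follows from Lemma~\ref{lem:transport}. In general we use induction on the order $o$, for all $\sigma$ and all inputs at once. Put $E=E_{u_1}$.

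\smallskip
{\bf Step I. Reduction to curves with one vertex.}
Let $x\in\Sigma(E)$ have level at most two, and compare \eqref{eq:local} for the two pairs. If $\gamma$ has several vertices, they have order less than $o$. Applying the induction hypothesis from the leaves to the root, we see that the two terms of $\gamma$ agree. If $\gamma$ has one vertex, at $y$, its terms are an instance of the theorem of order $o$ for the local model $(X_\sigma)_y$. They agree if $y$ has level at most two.

Let $F_j\subset\Sigma(E)$ be the set of positions of rays of slope $u_1$ starting at points of level at least $j$. It is contained in a finite union of cones of dimension at most $n-j$. We have shown that
\begin{equation}\label{eq:shadow}
\spe_xZ=\spe_xZ'\quad\text{if $x\notin F_3$ has level at most two.}
\end{equation}

\smallskip
{\bf Step II. Strata of dimension at most one.}
Choose corresponding models of $E$ and $E'$ on which $Z$ and $Z'$ are defined. A stratum of dimension at most one corresponds to a cone of dimension at least $n-2$. The interior of this cone is not contained in $F_3$. By \eqref{eq:shadow} and \eqref{eq:sp}, $Z$ and $Z'$ agree on the stratum. This proves the theorem in order $o$ when $Z$ is a number. From now on $Z$ is a divisor class.

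\smallskip
{\bf Step III. The case $\dim D_\sigma=3$.}
Put $T=D_\sigma$ and let $\bar u$ be the image of $u_1$ in $\Sigma(T)$. If $\bar u=0$, the position of a ray of slope $u_1$ has the same level as its starting point. Then \eqref{eq:shadow} gives $Z\sim Z'$.

If $\bar u\ne0$, then $E$ has level at most two. If its level is at most one, it is toric, and $Z=Z'$ by Step II. So we may assume that $\bar u$ spans the ray of a component $S$ of $\partial T$.

Apply Proposition~\ref{prop:sweep} to both pairs, so that $Z=Z_1$. In a curve contributing to $R_x$, the vertex with the interior marking has level at most two. Every other vertex has level at most two or order less than $o$. Working from the leaves to the root gives $R_x=R'_x$. For $a\ge2$ the numbers $Z_a^y$ agree for the two pairs, by Step II. The term $a=1$ occurs only when $x$ lies over the ray of $S$. So $W\sim W'$ by Lemma~\ref{lem:tight}.

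Take $x=u_1$. The only point $y$ of level three with $x\in y+\RR_{>0}u_1$ is $y=0$. Thus \eqref{eq:sweep} gives $q_1^*(Z-Z')=0$, and $Z=Z'$.

\smallskip
{\bf Step IV. The case $\dim D_\sigma\ge4$.}
By Step III, the one-vertex terms in Step I also agree when $y$ has level three. So \eqref{eq:shadow} holds with $F_4$ in place of $F_3$. A two-dimensional stratum of our model of $E$ corresponds to a cone of dimension $n-3$, whose interior is not contained in $F_4$. Hence $Z$ and $Z'$ agree on all strata of dimension at most two. Lemma~\ref{lem:test} finishes the proof.
\end{proof}

For $k\ge2$ and non-zero contact orders $u_1,\dots,u_k$ on $X$, let $M$ be the space of genus zero maps of class $\beta$ with contact orders $(0,u_1,\dots,u_k)$. The invariants of the Frobenius structure conjecture are
\[
N_\beta(u_1,\dots,u_k):=\int_{[M]^{\virt}}\psi_0^{k-2}\,\ev_0^*[\mathrm{pt}].
\]

\begin{corollary}\label{cor:genus0}
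Matched tight maximal pairs have the same numbers $N_\beta(u_1,\dots,u_k)$. For $u\ne0$, they have the same numbers $\Gamma_{0,\beta}(X;u)\cdot C$, where $C$ is a curve class in a stratum of dimension at most two of any model of $E_u$.
\end{corollary}

\begin{proof}
The second claim is Theorem~\ref{thm:genus0} with $\sigma=\{0\}$ and $k=1$.

For the first, $N_\beta$ is the push-forward of $\psi_0^{k-2}\cap[M]^{\virt}$ to $\LH^0(X)$. Specialize it at a point $x$ in the interior of a maximal cone. The gluing in \cite{R} is an identity of virtual cycles, and $\psi_0$ restricts to the cotangent class at the vertex carrying the marking. So \eqref{eq:local} holds with $\psi_0^{k-2}$ inserted at that vertex. Its local model is the same toric variety for both pairs. The classes entering it along its edges agree by Theorem~\ref{thm:genus0}.
\end{proof}

\subsection{Calabi--Yau threefolds}\label{sec:CY}
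A \emph{maximal Kulikov degeneration} is a projective family $\cX\to\Delta$ over a pointed smooth curve, smooth away from the marked point, such that $\cX$ is smooth and $K_\cX\sim0$. The special fibre is required to be a reduced simple normal crossing divisor $\bigcup X_v$ with connected intersections and a zero-dimensional stratum. Each $X_v$, with its double locus as boundary, is then a maximal pair.

In relative dimension three, a \emph{matching} of two such degenerations is an isomorphism of their dual complexes together with matchings of corresponding components. These must use one deformation for each double surface. They must also use one group $\sA$, which receives the curve classes of both special fibres and whose degree is relatively ample on both families.

\begin{theorem}\label{thm:CY}
Let $\cX$ and $\cX'$ be matched maximal Kulikov degenerations of threefolds with tight components. For all $g$ and all $\beta$ of positive degree,
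\[
N_{g,\beta}(\cX_t)-\sum_vN_{g,\beta}(X_v,\partial X_v)
=N_{g,\beta}(\cX'_t)-\sum_vN_{g,\beta}(X'_v,\partial X'_v),
\]
where $N_{g,\beta}$ denotes the invariant without markings.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:gluing}, $N_{g,\beta}(\cX_t)$ is a sum of terms $c_\gamma\Gamma_\gamma$ over rigid tropical curves without legs. Such curves have no contracted edge, and we may use the same finite set of them for both families. The curves consisting of one vertex at a vertex of $P$ give the subtracted terms.

Let $\gamma$ be any other curve. A vertex of $\gamma$ lying at a vertex of $P$ has at least one edge, so its classes for the two families agree by Theorem~\ref{thm:threefold}. At any other point of $P$, the pair $Y_y$ is a local model of level at most two of an adjacent component. There the classes agree by Lemma~\ref{lem:transport}. The same lemma identifies the gluing maps in \eqref{eq:glue}, so $\Gamma_\gamma=\Gamma'_\gamma$.
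\end{proof}

\begin{example}
Consider the family $x_iy_i=tq_i$, $1\le i\le4$, in $\PP^7$, with general quadrics $q_i$. Blow up the four divisors $\{x_i=t=0\}$. The result has local equations $x_1y_1=\dots=x_ry_r=t$, and its dual complex is the boundary of a four-cube. Each component is the blow-up of $\PP^3$ along general conics in some of the coordinate planes. The standard triangulation of the cube gives a maximal Kulikov degeneration whose components are models of these. They are tight by Lemma~\ref{lem:criteria}(3) and (4). Only the component with four conics contributes a subtracted term.
\end{example}

\subsection{The recursion}\label{sec:recursion}
We have phrased the proofs as comparisons, but they can be read for a single pair. Take $n=3$, and suppose that the classes of order less than $o$ and the classes of the local models of level at most two are known. A class $\Gamma$ of order $o$ then satisfies two sets of linear conditions.
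\begin{enumerate}
\item For $x\ne0$, $\spe_x\Gamma$ equals the known right-hand side of \eqref{eq:local}.
\item For all $\alpha_2,\dots,\alpha_k$, the right-hand sides of \eqref{eq:sweep}, for $x\ne0$, are the specializations of a single class $w+[\varphi]$ with $w\in H^2(X)$.
\end{enumerate}
Condition (2) involves $H^2(X)$ only through its image in $\bigoplus H^2(D_i)$. Steps II and III in the proof of Theorem~\ref{thm:threefold} show that the associated homogeneous system has only the zero solution. So $\Gamma$ is the unique solution of (1) and (2). The proof of Theorem~\ref{thm:genus0} gives a recursion of the same kind for the restrictions of the classes $Z$ to strata of dimension at most two.

\section{Example: The cubic threefold}\label{sec:example}

Let $q_0$ and $q_4$ be general quadrics, and consider the smooth cubic
\[
\overline X=\{x_1x_2x_3=x_0q_0+x_4q_4\}\subset\PP^4 .
\]
The hyperplane sections $\{x_0=0\}$ and $\{x_4=0\}$ are smooth cubic surfaces, and their sum is anticanonical. They meet in a triangle of lines $\ell_1\cup\ell_2\cup\ell_3$. Their union has normal crossings except at the three corners, where it has the local equation $z(z-xy)=0$.

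Blowing up the line $\{x=z=0\}$ is crepant if we add the exceptional divisor to the boundary. In the chart $z=xz_1$ the new boundary is $xz_1(z_1-y)=0$, which has simple normal crossings. So let $X$ be obtained by blowing up $\ell_1$ and then the strict transform of $\ell_2$, and put
\[
D=D_1+D_2+G_1+G_2 .
\]
Here $D_1,D_2$ are the two cubic surfaces and $G_1,G_2$ are the exceptional divisors. Then $(X,D)$ is a maximal pair whose dual complex is the boundary of a tetrahedron. It has no toric model, since $X$ is irrational \cite{CG}.

The space $H^2(X)$ has the basis $H,G_1,G_2$, where $H$ is the hyperplane class. Its degrees on three of the one-dimensional strata are as follows.
\[
\begin{array}{l|rrr}
 & H & G_1 & G_2\\ \hline
G_1\cap G_2 & 0 & 0 & -1\\
D_1\cap D_2 & 1 & 1 & 1\\
D_1\cap G_1 & 1 & -1 & 1
\end{array}
\]
The determinant is non-zero, so $(X,D)$ is tight by Lemma~\ref{lem:criteria}(1). Moreover $D_1=H-G_1-G_2$, so the boundary components span $H^2(X)$. Its image in the cohomology of the four surfaces can thus be read off from their boundary curves and normal bundles. By Theorem~\ref{thm:threefold}, these four Looijenga pairs with their normal bundles determine the Gromov--Witten classes of $(X,D)$ with non-zero contact orders in every genus.

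The lines meeting $\ell_1$ illustrate the role of the swept divisor. Work on the first blow-up, where $G_1\cong\PP^1\times\PP^1$ has fibre class $f=H|_{G_1}$ and section class $s=-G_1|_{G_1}$. These lines are $\AA^1$-curves. They sweep out a divisor $W=aH-bG_1$, and their boundary points trace out $Z=af+bs$.

Both boundary curves of $G_1$ have class $f+s$. Each meets $Z$ in ten points, given by the ten lines meeting $\ell_1$ in the corresponding cubic surface. So the boundary of $G_1$ gives only the relation $a+b=10$. Now restrict $W$ to $D_1$. The ten lines form five conics residual to $\ell_1$, so
\[
aH|_{D_1}-b\ell_1=5(H|_{D_1}-\ell_1).
\]
Hence $a=b=5$. Since $b=Z\cdot f$, five further lines pass through a general point of $\ell_1$. This recovers the classical count of six lines through a general point of a cubic threefold from the Picard lattice of a cubic surface.

\end{document}
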